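\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\partial}
\newcommand{\ol}{\overline}

\title{On the Levi problem for $q$-complete domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $3\le q\le n-2$. We construct a bounded domain in $\C^n$ which is locally $q$-complete but not $q$-complete. This answers the Levi problem for $q$-complete domains in the negative. We also show that the Behnke--Stein theorem fails for $2\le q\le n-2$. On the positive side, the vanishing of Dolbeault cohomology in degrees $\ge q$ is a local property for domains with locally finite topology.
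\end{abstract}

\section{Introduction}

A smooth real function on a complex manifold of dimension $n$ is called \emph{$q$-convex} if its Levi form has at least $n-q+1$ positive eigenvalues at every point. Following Andreotti and Grauert \cite{AG}, a manifold is \emph{$q$-complete} if it has a $q$-convex exhaustion function. The $1$-complete manifolds are the Stein manifolds, and on a $q$-complete manifold coherent cohomology vanishes in degrees $\ge q$.

An open set $\Omega\subset\C^n$ is \emph{locally $q$-complete} if every point of $\pa\Omega$ has a neighborhood $V$ such that $\Omega\cap V$ is $q$-complete. The Levi problem for $q$-complete domains asks whether $\Omega$ is then $q$-complete. We refer to the surveys \cite{C1,C2} for this circle of questions. Our main result is that the answer is no.

\begin{theorem}\label{main}
Let $3\le q\le n-2$. There is a bounded domain $\Omega\subset\C^n$ which is locally $q$-complete but not $q$-complete. More precisely, both
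$$\Omega\cap\{z_n\ne0\}\qquad\text{and}\qquad\Omega\cap\{|z_n|<1\}$$
are $q$-complete, while $\Omega$ is not homotopy equivalent to any $q$-complete manifold of dimension $n$.
\end{theorem}

For $q=1$ the problem has a positive answer, by the theorem of Oka, Bremermann and Norguet (see \cite{H}). For arbitrary $q$ the answer is positive when $\pa\Omega$ is of class $\mathcal C^2$, by the work of Eastwood and Vigna Suria \cite{EV}.

Without regularity of the boundary, weaker conclusions are known. A locally $q$-complete open set in $\C^n$ has an exhaustion which is locally a maximum of $q$-convex functions \cite{P1,M}. By the smoothing theorem of Diederich and Forn\ae ss \cite{DF}, it is therefore $(n-\lfloor n/q\rfloor+1)$-complete. Its coherent cohomology vanishes in degrees $\ge q+1$, by an argument of Jennane \cite{J} extended by V\^aj\^aitu \cite{V1}.

A related classical result is the theorem of Behnke and Stein \cite{BS}, according to which an increasing union of Stein open sets in $\C^n$ is Stein. Forn\ae ss \cite{F} showed that this is false for abstract manifolds. For larger $q$ it is false already in $\C^n$, and this is the first step of our construction.

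\begin{theorem}\label{union}
Let $2\le q\le n-2$. There is a bounded domain in $\C^n$ which is the union of an increasing sequence of $q$-complete open sets, but which is not homotopy equivalent to any $q$-complete manifold of dimension $n$.
\end{theorem}

Both examples have homology that is not finitely generated. If the topology near the boundary is finite, then the solvability of $\opa$ in the critical degree $q$ does pass from local to global. We say that $\Omega$ has \emph{locally finite topology} if, for all convex open sets $P'\Subset P\subset\C^n$, the restriction map $H^*(\Omega\cap P,\C)\to H^*(\Omega\cap P',\C)$ has finite rank. Examples are subanalytic open sets and domains whose boundary is locally the graph of a continuous function.

\begin{theorem}\label{positive}
Let $q\ge1$, and let $\Omega\subset\C^n$ be an open set with locally finite topology. Suppose that every point of $\pa\Omega$ has a neighborhood $V$ with $H^j(\Omega\cap V,\OO)=0$ for all $j\ge q$. (This holds if $\Omega$ is locally $q$-complete.) Then $H^j(\Omega,\OO)=0$ for all $j\ge q$.
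\end{theorem}

Theorem \ref{main} cannot hold for $q=1$. Nor can it hold for $q=n$, since every noncompact connected $n$-dimensional complex manifold is $n$-complete \cite{GW}. We do not decide the cases $q=2$ and $q=n-1$, and we do not know whether the finiteness assumption in Theorem \ref{positive} is necessary.

\section{Sketch of the proof}

The obstruction comes from Morse theory: if $X$ is $q$-complete of dimension $n$, then $H_{n+q-1}(X,\Z)$ is a free abelian group. Freeness can be lost in a direct limit, and we realize such a limit inside a ball.

We start from the cone $Y$ over the Fermat cubic, placed in $\C^m$ with $m\ge4$. Its complement is $(m-2)$-complete, and its homology in the critical degree is the first cohomology of the cubic. An isogeny of degree $3$ lifts to a finite map $g:Y\to Y$. One spare coordinate is enough to write $g$ as a limit of automorphisms of $\C^m$ (Section 4). Hence $Y$ can be embedded again, as a complete intersection, so that it winds several times around its original position.

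Repeating this produces an increasing union $D$ of $(m-2)$-complete open sets in the unit ball $B$. Its critical homology group has rank two and is not finitely generated (Section 5). The procedure is modelled on the way solenoids arise from H\'enon maps close to a noninvertible map, see \cite{HO}.

Next we replace the complement $A=B\setminus D$ by its product with a closed disc. This raises both the dimension and the index of convexity by one, and it leaves the critical homology group unchanged. The obstruction, however, is now spread over the whole disc. As soon as the centre of the disc is removed, we can write down an exhaustion with the required number of positive eigenvalues (Section 6).

Theorem \ref{positive} is proved independently in Section 7. There the Cauchy formula embeds the Dolbeault cohomology of $\Omega$ in a de Rham cohomology with holomorphic parameters, to which Grauert's bumping method applies.

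\section{Preliminaries}

Until the end of Section 6, homology and cohomology have integer coefficients. The unit ball is denoted by $B$, and $\Delta_r$ is the disc $\{|\tau|<r\}$ in $\C$.

The product of a $q$-complete manifold and a Stein manifold is $q$-complete. If $\varphi$ is a $q$-convex exhaustion, then $\{\varphi<c\}$ is $q$-complete, with exhaustion $-\log(c-\varphi)$.

The following fact is due to Andreotti and Frankel \cite{AF} for $q=1$, and to Sorani \cite{So} in general.

\begin{lemma}\label{morse}
Let $\varphi$ be a $q$-convex exhaustion of an $n$-dimensional complex manifold $X$. Then $H_{n+q-1}(X)$ is free. For every regular value $c$, the map $H_{n+q-1}(\{\varphi<c\})\to H_{n+q-1}(X)$ is injective.
\end{lemma}

\begin{proof}
After a small perturbation away from the level $c$, we may assume that $\varphi$ is a Morse function. A real subspace of dimension $n+q$ of the tangent space contains a complex subspace of dimension $q$. So the Hessian at a critical point cannot be negative definite on it, and all indices are at most $n+q-1$.

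Thus $X$ has the homotopy type of a CW complex of dimension at most $n+q-1$. Its top homology is a subgroup of the free group of cellular chains. Moreover $X$ is obtained from $\{\varphi\le c\}$ by attaching cells of dimension at most $n+q-1$, which gives the injectivity.
\end{proof}

\begin{lemma}\label{ci}
Let $f:\C^n\to\C^q$ be holomorphic and not identically zero, and let $Z=f^{-1}(0)$. Then $B\setminus Z$ is $q$-complete, and
$H_{n+q-1}(B\setminus Z)\to H_{n+q-1}(\C^n\setminus Z)$ is injective.
\end{lemma}

\begin{proof}
The Levi form of $\log|f|^2$ vanishes on the space of vectors $v$ with $df(v)\in\C f$, which has codimension at most $q-1$. Hence $-\log|f|^2-\log(1-|z|^2)$ is a $q$-convex exhaustion of $B\setminus Z$.

Let $\gamma$ be a cycle in $B\setminus Z$, contained in $\{|z|\le r\}$ with $r<1$. Put $\varphi_0=|z|^2-\log|f|^2$ and fix $a>\max_\gamma\varphi_0$. Choose a smooth convex nondecreasing function $\lambda$ which vanishes on $[0,r^2]$ and satisfies
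$$\lambda(t)\ge a+1+\max_{|z|^2\le t}\log|f|^2\qquad\text{for }t\ge1.$$
Then $\varphi=\varphi_0+\lambda(|z|^2)$ is a $q$-convex exhaustion of $\C^n\setminus Z$. For a regular value $c\in(a,a+1)$ we have $\gamma\subset\{\varphi<c\}\subset B\setminus Z$. By Lemma \ref{morse}, if $\gamma$ has dimension $n+q-1$ and bounds in $\C^n\setminus Z$, then it bounds in $B\setminus Z$.
\end{proof}

We also need Alexander duality. Let $W$ be a complex manifold homeomorphic to $\R^{2m}$, $m\ge2$, and let $A\subset W$ be closed. Since $H^2_c(W)=H^3_c(W)=0$, we have
\begin{equation}\label{alex}
H_{2m-3}(W\setminus A)\simeq H^3_c(W\setminus A)\simeq H^2_c(A).
\end{equation}
Here $H^*_c$ is sheaf cohomology with compact supports, which is invariant under proper homotopies. The isomorphism \eqref{alex} is compatible with biholomorphisms of $W$ and with restriction to closed subsets of $A$.

\section{Degenerating embeddings of a cubic cone}

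Fix $m\ge4$ and put $p=m-2$, so that $m+p-1=2m-3$. We write points of $\C^m$ as $\zeta=(x,y,z,w,w')$ with $w'\in\C^{m-4}$. The surface
$$Y=\{x^3+y^3+z^3=0,\ w=0,\ w'=0\}$$
is defined by $p$ equations. It is the cone over a smooth plane cubic $E$.

The punctured cone $Y\setminus\{0\}$ is a $\C^*$-bundle of nonzero degree over $E$. The conical structure of $Y$ and the Gysin sequence give
\begin{equation}\label{H}
H:=H^2_c(Y)\simeq H^2(Y,Y\setminus\{0\})\simeq H^1(Y\setminus\{0\})\simeq H^1(E)\simeq\Z^2 .
\end{equation}
For a $(2m-3)$-cycle $\gamma$ in $\C^m\setminus Y$, we denote by $[\gamma]\in H$ the class given by \eqref{alex}.

\begin{proposition}\label{wind}
There is an endomorphism $M$ of $H$ with $\det M=3$ and the following property. For every compact set $K\subset\C^m\setminus Y$ there is an automorphism $G$ of $\C^m$ such that $G(0)=0$, $G(Y)\cap K=\emptyset$, and
$$[G^{-1}\gamma]=M[\gamma]$$
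for every $(2m-3)$-cycle $\gamma$ in $K$.
\end{proposition}

\begin{proof}
Let $\omega=e^{2\pi i/3}$. The identity
$$(x-\omega y)^3-(x-\omega^2y)^3=3(\omega^2-\omega)\,xy(x+y)$$
provides independent linear forms $a(x,y)$ and $b(x,y)$ with $a^3+b^3=xy(x+y)$. Let $\Lambda(x,y,z,w,w')=(a,b,z,w,w')$. For $0\le\varepsilon\le1$ define
$$G_\varepsilon(x,y,z,w,w')=\Lambda\big(x^3+\varepsilon z,\ y^3+\varepsilon x,\ xyz+\varepsilon w,\ \varepsilon y,\ w'\big).$$
For $\varepsilon>0$ this is a polynomial automorphism fixing $0$, because one can solve successively for $y$, $x$, $z$ and $w$.

On $Y$ we have $(xyz)^3+x^3y^3(x^3+y^3)=0$. Therefore $G_0$ restricts to a map $g:Y\to Y$. This map is homogeneous of degree $3$, and $g^{-1}(0)=\{0\}$. It induces a holomorphic map $\hat g:E\to E$ with $\hat g^*\OO_E(1)\simeq\OO_E(3)$, so $\hat g$ has degree $3$. We put $M=g^*:H\to H$. Under \eqref{H} this is the action of $\hat g$ on $H^1(E)$, whose determinant is the degree of $\hat g$.

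There are constants $c,C>0$ such that
$$|g(\zeta)|\ge c|\zeta|^3,\qquad |G_\varepsilon(\zeta)-g(\zeta)|\le C\varepsilon|\zeta|\qquad(\zeta\in Y).$$
Hence the map $[0,1]\times Y\to\C^m$, $(\varepsilon,\zeta)\mapsto G_\varepsilon(\zeta)$, is proper. The preimage of $K$ is compact and does not meet $\{0\}\times Y$. So for small $\varepsilon_0>0$ the closed set
$$T=Y\cup\bigcup_{0\le\varepsilon\le\varepsilon_0}G_\varepsilon(Y)$$
is disjoint from $K$. We take $G=G_{\varepsilon_0}$.

A $(2m-3)$-cycle $\gamma$ in $K$ defines a class $u\in H^2_c(T)$ by \eqref{alex}. By naturality, $u|_Y=[\gamma]$ and $(G|_Y)^*u=[G^{-1}\gamma]$. The maps $G|_Y$ and $g$ are properly homotopic as maps from $Y$ to $T$. Thus $[G^{-1}\gamma]=g^*(u|_Y)=M[\gamma]$.
\end{proof}

\section{An increasing union}

We keep the notation of Section 4.

\begin{proposition}\label{tower}
There are $p$-complete open sets $D_0\Subset D_1\Subset\cdots$ in $B\subset\C^m$ whose union $D$ is connected and such that $H_{2m-3}(D)$ is not free.
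\end{proposition}

\begin{proof}
Along with the sets $D_k$ we construct automorphisms $\Phi_k$ of $\C^m$ fixing $0$. Given $\Phi_k$, we write
$$X_k=B\setminus\Phi_k(Y),\qquad
\theta_k:H_{2m-3}(X_k)\to H,\quad\theta_k(\gamma)=[\Phi_k^{-1}\gamma].$$
The set $\Phi_k(Y)$ is defined by $p$ entire functions. By Lemma \ref{ci}, $X_k$ has a $p$-convex exhaustion $\varphi_k$, and $\theta_k$ is injective. Since $Y$ is a cone, every cycle in $\C^m\setminus Y$ is homologous to one lying in a prescribed neighborhood of $0$. Hence $\theta_k$ is an isomorphism.

Start with $\Phi_0=\mathrm{id}$ and $D_{-1}=\emptyset$. Suppose that $\Phi_k$ and a smoothly bounded open set $D_{k-1}\Subset X_k$ have been chosen. Let $D_k=\{\varphi_k<c_k\}$, where the regular value $c_k$ is so large that
\begin{enumerate}
\item[(a)] $\ol D_{k-1}$ lies in a single component of $D_k$;
\item[(b)] $H_{2m-3}(D_k)\to H_{2m-3}(X_k)$ is surjective;
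\item[(c)] every $(2m-3)$-cycle in $D_{k-1}$ which bounds in $X_k$ bounds in $D_k$.
\end{enumerate}
This is possible because $X_k$ is connected and the groups $H_{2m-3}(X_k)$ and $H_{2m-3}(D_{k-1})$ are finitely generated. Now apply Proposition \ref{wind} to $K=\Phi_k^{-1}(\ol D_k)$, and put $\Phi_{k+1}=\Phi_k\circ G$. Then $D_k\Subset X_{k+1}$, and
\begin{equation}\label{step}
\theta_{k+1}(\gamma)=M\theta_k(\gamma)\qquad\text{for every $(2m-3)$-cycle $\gamma$ in $D_k$.}
\end{equation}
This completes the induction. The union $D$ is connected by (a).

Every chain in $D$ lies in some $D_k$. By \eqref{step}, the formula $\theta(\gamma)=M^{-k}\theta_k(\gamma)$, for $\gamma$ in $D_k$, defines a homomorphism $\theta:H_{2m-3}(D)\to H\otimes\Q$. If $\gamma$ lies in $D_k$ and $\theta(\gamma)=0$, then $\gamma$ bounds in $X_{k+1}$, and so in $D_{k+1}$ by (c). Thus $\theta$ is injective. Together with (b), this gives
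$$H_{2m-3}(D)\simeq\bigcup_{k\ge0}M^{-k}H\subset H\otimes\Q\simeq\Q^2 .$$
Each group in this union has index $3$ in the next one. So the union has rank two and is not finitely generated. Such a group is not free.
\end{proof}

\section{Local exhaustion functions}

Let $D=\bigcup D_k$ be as in Proposition \ref{tower}, and put $A=B\setminus D$. We consider the bounded domain
$$\Omega_1=(B\times\Delta_2)\setminus(A\times\ol\Delta_1)
=(D\times\Delta_2)\cup\big(B\times\{1<|\tau|<2\}\big)\subset\C^{m+1}.$$
In the next proof we cut off $p$-convex functions at the cost of one positive eigenvalue. Devices of this kind are familiar from the study of unions of $q$-complete spaces, cf.\ \cite{P2,V2}.

\begin{proposition}\label{local}
If $U=\Delta_1$ or $U=\Delta_2\setminus\{0\}$, then $\Omega_U=\Omega_1\cap(B\times U)$ is $(p+1)$-complete.
\end{proposition}

\begin{proof}
For $k\ge1$, let $\psi_k$ be a $p$-convex exhaustion of $D_k$, and choose a number $a_k>\max_{\ol D_{k-1}}\psi_k$. Let $h_k:\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,a_k]$ and to $1$ on $[a_k+1,\infty)$. Define $\chi_k=h_k\circ\psi_k$ on $D_k$ and $\chi_k=1$ on $B\setminus D_k$. Then $\chi_k$ is smooth on $B$, vanishes on $D_{k-1}$, and equals $1$ on $A$. It is locally constant outside the compact set
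$$T_k=\{a_k\le\psi_k\le a_k+1\}\subset D_k\setminus\ol D_{k-1}.$$
The sets $T_k$ are pairwise disjoint.

Next we choose smooth subharmonic functions $u_k\ge0$ on $U$ with two properties: $u_k\ge1$ on $U\cap\ol\Delta_1$, and on each compact subset of $U\setminus\ol\Delta_1$ all but finitely many $u_k$ vanish. For $U=\Delta_1$ we take $u_k=1$. For $U=\Delta_2\setminus\{0\}$ we take
$$u_k(\tau)=\lambda(1-k\log|\tau|),$$
where $\lambda$ is smooth, convex and nondecreasing, $\lambda=0$ on $(-\infty,0]$, and $\lambda(1)=1$.

Let $\rho\ge0$ be a smooth strictly plurisubharmonic exhaustion of $B\times U$, and put
$$\Psi(\zeta,\tau)=\rho(\zeta,\tau)+\sum_{k\ge1}\chi_k(\zeta)u_k(\tau).$$
Near a point with $\zeta\in D$ almost all $\chi_k$ vanish. Near a point with $|\tau|>1$ almost all $u_k$ vanish. So the sum is locally finite on $\Omega_U$, and $\Psi$ is smooth there. As a function on $B\times U$ with values in $[0,+\infty]$, $\Psi$ is lower semicontinuous and equals $+\infty$ outside $\Omega_U$. Since $\Psi\ge\rho$, the sets $\{\Psi\le c\}$ are compact subsets of $\Omega_U$. Thus $\Psi$ is an exhaustion.

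It remains to study the Levi form $\mathcal L\Psi$ at a point $(\zeta,\tau)\in\Omega_U$. If $\zeta\notin T_j$, the term $\chi_ju_j$ is plurisubharmonic near this point. So $\mathcal L\Psi$ is positive definite unless $\zeta\in T_k$ for some $k$, and then only the $k$-th term needs attention.

In that case, let $P\subset\C^m$ be a subspace of dimension $m-p+1$ on which $\mathcal L\psi_k$ is positive at $\zeta$. Set
$$P'=\big(P\cap\ker\pa\psi_k(\zeta)\big)\times\C .$$
For $v=(v',v'')\in P'$, all terms of $\mathcal L(\chi_ku_k)(v)$ that contain $\pa\psi_k(v')$ vanish. We are left with
$$\mathcal L(\chi_ku_k)(v)=u_k\,h_k'(\psi_k)\,\mathcal L\psi_k(v')+\chi_k\,\mathcal Lu_k(v'')\ge0 .$$
Therefore $\mathcal L\Psi\ge\mathcal L\rho>0$ on $P'\setminus\{0\}$. Since
$$\dim P'\ge m-p+1=(m+1)-(p+1)+1,$$
the function $\Psi$ is $(p+1)$-convex.
\end{proof}

\begin{proof}[End of the proof of Theorems \ref{main} and \ref{union}]
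Let $R\subset\C$ be a bounded annulus.

For Theorem \ref{main}, take $p=q-1\ge2$ and $m=q+1$. Applying \eqref{alex} in $B\times\Delta_2$ and in $B$, we obtain
$$H_{2m-1}(\Omega_1)\simeq H^2_c(A\times\ol\Delta_1)\simeq H^2_c(A)\simeq H_{2m-3}(D).$$
This group is not free, by Proposition \ref{tower}. Put $\ell=n-q-2\ge0$ and $\Omega=R^\ell\times\Omega_1\subset\C^n$, with last coordinate $z_n=\tau$. By Proposition \ref{local}, the sets $\Omega\cap\{z_n\ne0\}$ and $\Omega\cap\{|z_n|<1\}$ are $q$-complete. Since $\{z_n\neq 0\}$ and $\{|z_n|<1\}$ cover $\C^n$, the domain $\Omega$ is locally $q$-complete.

We have $\ell+2m-1=n+q-1$. By the K\"unneth formula, $H_{n+q-1}(\Omega)$ contains a copy of $H_{2m-1}(\Omega_1)$. Subgroups of free abelian groups are free, so $H_{n+q-1}(\Omega)$ is not free. By Lemma \ref{morse}, $\Omega$ is not homotopy equivalent to a $q$-complete manifold of dimension $n$.

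For Theorem \ref{union}, take $p=q$, $m=q+2$ and $\ell=n-q-2$. The domain $R^\ell\times D$ is the increasing union of the $q$-complete sets $R^\ell\times D_k$. Its homology in degree $\ell+2m-3=n+q-1$ contains $H_{2m-3}(D)$, and we conclude in the same way.
\end{proof}

\section{Domains with locally finite topology}

In this section $\Omega$ satisfies the assumptions of Theorem \ref{positive}. We use the bumping method of \cite{G,AG}, together with three standard facts about Fr\'echet spaces.
\begin{itemize}
\item For a Stein manifold $V$, the functor $F\mapsto\OO(V,F)=\OO(V)\widehat\otimes F$ is exact, and the $\opa$-equation on $V$ can be solved for $F$-valued forms.
\item The range of a continuous linear map is closed if it has finite codimension.
\item The sum of a surjective operator and a compact operator has range of finite codimension (L.~Schwartz \cite{Sc}).
\end{itemize}

Consider the Stein manifold
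$$S=\{(z,t)\in\C^n\times\C^n\mid z_i\ne t_i\ \text{for }i=1,\dots,n\}.$$
For an open set $G\subset S$, put $G_\Omega=G\cap(\Omega\times\C^n)$. Let $\mathcal K^\bullet(G)$ be the Fr\'echet complex of smooth forms on $G_\Omega$ in the differentials $dz$, $d\bar z$ and $d\bar t$, with differential $\mathrm D=d_z+\opa_t$. We write $\mathcal Z^j(G)$ for its cocycles and $\mathcal H^j(G)$ for its cohomology. Finally, let $N=n+q$.

\begin{lemma}\label{summand}
$H^j(\Omega,\OO)$ is a direct summand of $\mathcal H^{n+j}(S)$.
\end{lemma}

\begin{proof}
Let $\mathcal A^\bullet$ be the complex of sheaves of holomorphic forms in $dz$ on $S_\Omega$, with differential $\pa_z$. The smooth forms above give a fine resolution of it. Under the projection $\pi:S_\Omega\to\Omega$, preimages of balls are Stein. So $\mathcal H^*(S)$ is the hypercohomology of $\pi_*\mathcal A^\bullet$ on $\Omega$.

Define morphisms of complexes $\OO[-n]\to\pi_*\mathcal A^\bullet\to\OO[-n]$ by
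$$f\mapsto\frac{f(z)\,dz_1\wedge\dots\wedge dz_n}{\prod_i(z_i-t_i)},\qquad
\alpha\mapsto\Big(t\mapsto\frac1{(2\pi i)^n}\int_{|z_1-t_1|=\dots=|z_n-t_n|=\delta}\alpha(\cdot,t)\Big).$$
If $\alpha$ is a section over an open set $U\subset\Omega$, the integral is defined for $t\in U$ and small $\delta$. It does not depend on $\delta$, and it vanishes on $\pa_z$-exact forms. By the Cauchy formula, the composition of the two morphisms is the identity.
\end{proof}

\begin{lemma}\label{small}
Every point of $S$ is the centre of a ball $W\Subset S$ with the following properties. If $V\subset W$ is a Stein open set, then $\mathcal H^j(V)=0$ for $j\ge N$. If moreover $V'\subset V$ is Stein and Runge in $V$, then $\mathcal Z^{N-1}(V)\to\mathcal Z^{N-1}(V')$ has dense image.
\end{lemma}

\begin{proof}
Every point of $\C^n$ has a neighborhood $V_0$ such that $\Omega_0=\Omega\cap V_0$ satisfies $H^j(\Omega_0,\OO)=0$ for $j\ge q$. Choose $W$ so that its projection to the $z$-space lies in such a $V_0$. Let $F$ be the space of smooth $\opa$-closed $(0,q-1)$-forms on $\Omega_0$.

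The groups $H^j(\Omega_0\times V,\OO)$ are computed by the complex $\OO(V,\mathcal C^{0,\bullet}(\Omega_0))$. So they vanish for $j\ge q$, and every class of degree $q-1$ is represented by an element of $\OO(V,F)$.

The manifold $V_\Omega$ is isomorphic to the submanifold of points $(\zeta,z,t)\in\Omega_0\times V$ with $\zeta=z$. Impose the equations $\zeta_i=z_i$ one at a time, and use the exact cohomology sequence of a principal smooth hypersurface at each step. This shows that $H^j(V_\Omega,\OO)=0$ for $j\ge q$, and that restriction to $V_\Omega$ is surjective in degree $q-1$.

Now filter $\mathcal K^\bullet(V)$ by the degree in $dz$, which is at most $n$. The graded pieces are sums of copies of the Dolbeault complex of $V_\Omega$. It follows that $\mathcal H^j(V)=0$ for $j\ge N$. It also follows that every element of $\mathcal Z^{N-1}(V)$ is, up to a coboundary, of the form $dz_1\wedge\dots\wedge dz_n\wedge\beta|_{V_\Omega}$ with $\beta\in\OO(V,F)$.

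The same description holds for $V'$, and $\OO(V,F)$ is dense in $\OO(V',F)$. Coboundaries on $V'_\Omega$ are limits of coboundaries of compactly supported forms. This proves the density.
\end{proof}

The assumption on the topology of $\Omega$ enters only in the next lemma.

\begin{lemma}\label{finite}
Let $G\Subset G'\subset S$ be open sets. If $\mathcal H^N(G')\to\mathcal H^N(G)$ is surjective, then $\mathcal H^N(G)$ has finite dimension.
\end{lemma}

\begin{proof}
Call $P\times Q\subset S$ a box if $P,Q\subset\C^n$ are open and convex. Let $\mathcal E^\bullet$ denote the de Rham complex. The subcomplex
$$L^\bullet(P\times Q)=\OO\big(Q,\mathcal E^\bullet(\Omega\cap P)\big)\subset\mathcal K^\bullet(P\times Q)$$
has the same cohomology as $\mathcal K^\bullet(P\times Q)$. We claim that for boxes $P'\times Q'\Subset P\times Q$, the restriction map on $L^\bullet$ is homotopic to a compact operator, by a continuous linear homotopy.

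Indeed, take a locally finite convex covering of $\Omega\cap P$. Weil's proof of de Rham's theorem \cite{W} gives a continuous homotopy equivalence between $\mathcal E^\bullet(\Omega\cap P)$ and the cochain complex of its nerve. The latter is the dual of a complex of vector spaces, so it is continuously homotopy equivalent to its cohomology. The same holds for $\Omega\cap P'$. By our assumption on $\Omega$, the restriction $\mathcal E^\bullet(\Omega\cap P)\to\mathcal E^\bullet(\Omega\cap P')$ is therefore homotopic to a continuous chain map of finite rank. The claim now follows from Montel's theorem for $Q'\Subset Q$.

Choose boxes $B_i^0\Supset B_i^1\Supset\dots\Supset B_i^s$ in $G'$, for $i=1,\dots,s$, such that the $B_i^s$ cover $\ol G$. Intersections of boxes are boxes. Let $C_\nu$ be the total alternating \v Cech complex of $L^\bullet$ for the family $(B_i^\nu)_i$. Apply the above homotopies on each intersection. This shows that the restriction $C_\nu\to C_{\nu+1}$ is homotopic to a chain map $\kappa_\nu+\sigma_\nu$, where $\kappa_\nu$ is compact and $\sigma_\nu$ raises the \v Cech degree by one. The \v Cech degree is at most $s-1$, so $\sigma_{s-1}\cdots\sigma_0=0$. Hence $C_0\to C_s$ is homotopic to a compact chain map.

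Let $C$ be the total \v Cech complex of $\mathcal K^\bullet$ for the covering $(B_i^s\cap G)_i$ of $G$. It computes $\mathcal H^*(G)$, while $C_0$ computes $\mathcal H^*(\bigcup_iB_i^0)$. By hypothesis, the map $C_0\to C$ is surjective on cohomology of degree $N$. It is homotopic to a compact chain map $\kappa$. So every $N$-cocycle of $C$ is the sum of a coboundary and the image under $\kappa$ of a cocycle. By Schwartz's theorem, the coboundaries have finite codimension.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{positive}]
Let $\psi\ge0$ be a smooth strictly plurisubharmonic exhaustion of $S$, and write $S_c=\{\psi<c\}$. Fix $c_0>0$. Choose balls $W_1,\dots,W_r$ as in Lemma \ref{small} and smooth functions $\eta_i\ge0$ with compact support in $W_i$, such that $\sum\eta_i\le1$ with equality on $S_{c_0+1}$. For small $\varepsilon\in(0,1)$, all the functions $\psi-\varepsilon\sum_{i\le k}\eta_i$ are plurisubharmonic. For $c\le c_0$, their sublevel sets at the level $c$ form a chain
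$$S_c=G_0\subset G_1\subset\dots\subset G_r=S_{c+\varepsilon}.$$
Put $V=G_k\cap W_k$ and $V'=G_{k-1}\cap W_k$. Then $G_k=G_{k-1}\cup V$ and $G_{k-1}\cap V=V'$. Both $V$ and $V'$ are Stein, and $V'$ is Runge in $V$.

By Lemma \ref{small} and the Mayer--Vietoris sequence, $\mathcal H^j(G_k)\to\mathcal H^j(G_{k-1})$ is surjective for $j=N$ and bijective for $j>N$. Since $c_0$ is arbitrary, Lemma \ref{finite} shows that $\mathcal H^N(S_c)$ has finite dimension for every $c$. The same is then true of $\mathcal H^N(G_k)$, which is a quotient of $\mathcal H^N(S_{c+\varepsilon})$. In particular the coboundaries are closed in $\mathcal Z^N(G_k)$.

Let $(1-\vartheta,\vartheta)$ be a partition of unity on $G_k$ subordinate to $(G_{k-1},V)$. The connecting homomorphism is induced, up to sign, by the continuous map
$$\mathcal Z^{N-1}(V')\to\mathcal Z^N(G_k),\qquad a\mapsto\mathrm D\vartheta\wedge a .$$
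It sends the dense image of $\mathcal Z^{N-1}(V)$ into the coboundaries, so it induces the zero map. Hence $\mathcal H^N(G_k)\simeq\mathcal H^N(G_{k-1})$.

Moreover, $\mathcal Z^{N-1}(G_k)$ has dense image in $\mathcal Z^{N-1}(G_{k-1})$. To see this, let $a\in\mathcal Z^{N-1}(G_{k-1})$, and choose $b_\nu\in\mathcal Z^{N-1}(V)$ converging to $a$ on $V'_\Omega$. The forms $a_\nu=(1-\vartheta)a+\vartheta b_\nu$ belong to $\mathcal K^{N-1}(G_k)$ and satisfy $\mathrm Da_\nu=\mathrm D\vartheta\wedge(b_\nu-a)\to0$. By the open mapping theorem there are $e_\nu\to0$ with $\mathrm De_\nu=\mathrm Da_\nu$. The cocycles $a_\nu-e_\nu$ converge to $a$ in $\mathcal K^{N-1}(G_{k-1})$.

The step $\varepsilon$ does not depend on $c\le c_0$ and may be decreased, and $S_0$ is empty. We conclude that $\mathcal H^j(S_c)=0$ for all $c$ and all $j\ge N$. We also conclude that $\mathcal Z^{j-1}(S_{c+1})\to\mathcal Z^{j-1}(S_c)$ has dense image. For $j=N$ this was just shown, and for $j>N$ it holds because all these cocycles are coboundaries.

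The Mittag-Leffler procedure now applies. Given a cocycle of degree $j\ge N$ on $S_\Omega$, its primitives on the sets $S_1,S_2,\dots$ can be corrected successively by cocycles so that they converge. Thus $\mathcal H^j(S)=0$ for $j\ge n+q$, and Lemma \ref{summand} gives $H^j(\Omega,\OO)=0$ for $j\ge q$.
\end{proof}

\end{document}
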